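\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\hf}{\tfrac12}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Nyman--Beurling distance to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming only the Riemann hypothesis, we express the Nyman--Beurling--B\'aez-Duarte distance $d_N$ in terms of finitely many zeros of $\zeta$, with an error $O(\exp(-\log^cN))$. We deduce that $d_N^2$ oscillates at order $1/\log^2N$ and that, unconditionally, it has no two-term expansion in powers of $1/\log N$. We also weaken the hypothesis $\sum_{|\Im\rho|\le T}|\zeta'(\rho)|^{-2}\ll T^{3/2-\delta}$ in a theorem of Bettin, Conrey and Farmer to $T^{2-\delta}$, and show that the exponent $2$ is sharp for the error term given by their proof.
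\end{abstract}

\maketitle

\section{Introduction}

For a Dirichlet polynomial $A$ put
\[
I(A)=\frac1{2\pi}\int_{-\infty}^\infty|1-\zeta A(\hf+it)|^2\frac{dt}{\frac14+t^2},
\]
and let $d_N^2$ be the least value of $I(A)$ for $A(s)=\sum_{n\le N}a_nn^{-s}$. Refining the criterion of Nyman and Beurling, B\'aez-Duarte \cite{BD} proved that the Riemann hypothesis (RH) is equivalent to $d_N\to0$.

Let $\rho$ run over the distinct non-trivial zeros, with ordinates $\gamma$ and multiplicities $m(\rho)$, and let $\gamma_0$ be Euler's constant. Put
\[
C=\sum_\rho\frac{m(\rho)^2}{|\rho|^2},\qquad C_0=2+\gamma_0-\log4\pi,\qquad J(T)=\sum_{|\gamma|\le T}\frac1{|\zeta'(\rho)|^2}.
\]
On RH we have $C_0=\sum m(\rho)/|\rho|^2$. Under the same hypothesis Balazard and de Roton \cite{BR} obtained $d_N^2\ll(\log\log N)^{5/2+\eps}(\log N)^{-1/2}$. Burnol \cite{Bur}, sharpening \cite{BBLS}, proved $\liminf d_N^2\log N\ge C$. Bettin, Conrey and Farmer \cite{BCF} showed that this lower bound is attained by
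\[
V_N(s)=\sum_{n\le N}\Big(1-\frac{\log n}{\log N}\Big)\frac{\mu(n)}{n^s}
\]
if RH holds and $J(T)\ll T^{3/2-\delta}$. Their proof gives
\begin{equation}\label{bcf}
I(V_N)=\frac{C_0}{\log N}+O\Big(\frac1{\log^2N}\Big).
\end{equation}
Burnol's bound has no error term, so this determines only the leading term of $d_N^2$.

Our aim is to determine $d_N^2$ beyond every power of $1/\log N$, with no hypothesis on $\zeta'(\rho)$. Let
\[
\omega(s)=\frac{s^2\zeta(1-s)}{(1-s)^2\zeta(s)},\qquad c_n(z)=\int_n^{n+1}x^{z-2}dx,\qquad \phi(z)=\frac1{p_0}\int_0^\infty p(x)x^{z-2}dx.
\]
Here $p(x)=x$ on $(0,1)$, $p(x)=x-n(n+1)\log(1+1/n)$ on $[n,n+1)$, and $p_0^2=\int_0^\infty p(x)^2x^{-2}dx$. For $0<\Re z,\Re w<1$ define the holomorphic kernels
\begin{align*}
\Xi(z,w)&=\phi(z)\phi(w)+\sum_{n\ge1}\big(n(n+1)c_n(z)c_n(w)-c_n(z+w)\big),\\
K_N(z,w)&=\frac{N^{z+w-1}\omega(z)\omega(w)-1}{z+w-1}+\Xi(z,w).
\end{align*}
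Let $\mathbf G$ and $v$ be the matrix and vector, indexed by the pairs $(\rho,j)$ with $|\gamma|\le T$ and $0\le j<m(\rho)$, whose entries are $\partial_z^j\partial_w^{j'}K_N(\rho,\bar\rho')$ and $j!/(1-\rho)^{j+1}$.

\begin{theorem}\label{t1}
Assume RH. There is a constant $c>0$ such that, for large $N$ and uniformly for $15\le T\le\exp(\log^cN)$, the matrix $\mathbf G$ is positive definite and
\[
d_N^2=v^*\mathbf G^{-1}v+O(1/T).
\]
\end{theorem}

We do not reach an error $O(N^{-c})$. What happens at order $1/\log^2N$ can be made quite explicit. On RH, put
\[
a_\rho=(-1)^{m(\rho)-1}m(\rho)\frac{\omega(\rho)}\rho,\qquad S(u)=\sum_\rho a_\rho e^{i\gamma u}.
\]
The series converges in $L^2$, uniformly over all unit intervals. Its sum is real, and $S^2$ has mean value $C$.

\begin{theorem}\label{t2}
Assume RH. Uniformly for $N\le M\le2N$,
\[
d_N^2-d_M^2=\frac1{\log^2N}\Big(\int_{\log N}^{\log M}S(u)^2\,du+o(1)\Big).
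\]
\end{theorem}

\begin{corollary}
Unconditionally, there are no constants $a,b$ such that
\[
d_N^2=\frac a{\log N}+\frac{b+o(1)}{\log^2N}.
\]
\end{corollary}

Summing Theorem \ref{t2} over dyadic ranges gives $d_N^2\sim C/\log N$. The error in this formula is governed by close pairs of zeros. Let $\tau(\rho)=\min(1,\min_{\rho'\ne\rho}|\rho-\rho'|)$.

\begin{theorem}\label{t3}
\textup{(i)} On RH we have, for an absolute constant $B$,
\[
d_N^2=\frac C{\log N}+O\Big(\frac1{\log N}\sum_\rho\frac{\log^B|\rho|}{|\rho|^2(1+\tau(\rho)\log N)}\Big).
\]

\textup{(ii)} If RH holds and $\sum_\rho\tau(\rho)^{-1}|\rho|^{-2+\delta}<\infty$ for some $\delta>0$, then
\[
d_N^2=\frac C{\log N}+\frac1{\log^2N}\Big(\kappa-\sum_{\rho\ne\rho'}a_\rho\bar a_{\rho'}\frac{N^{i(\gamma-\gamma')}}{i(\gamma-\gamma')}+o(1)\Big).
\]
The series converges absolutely, and the constant $\kappa$ is the limit of \eqref{kappa}.

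\textup{(iii)} The estimate $d_N^2=C_0/\log N+O(\log^{-1-\delta}N)$ holds for some $\delta>0$ if and only if RH is true, the zeros are simple, and $\tau(\rho)\gg|\rho|^{-b}$ for some $b$.
\end{theorem}

On RH, Taylor's formula gives $\zeta'(\rho)\ll\tau(\rho)|\rho|^\eps$. So by Cauchy's inequality the hypothesis in (ii) already follows from $J(T)\ll T^{3-\delta}$ for some $\delta>0$.

For the polynomial $V_N$ itself we find the critical exponent.

\begin{theorem}\label{t4}
\textup{(i)} If RH holds and $J(T)\ll T^{2-\delta}$ for some $\delta>0$, then \eqref{bcf} holds.

\textup{(ii)} Conversely, \eqref{bcf} implies RH and $J(T)\ll T^{2+\eps}$ for every $\eps>0$.

\textup{(iii)} On RH, $\ I(V_N)-d_N^2\ge\big((\log4\pi-1)^2+o(1)\big)/\log^2N$.
\end{theorem}

Thus $V_N$ is not optimal at the second order. The constant in (iii) is about $50C_0$, which is consistent with the poor numerical performance of $V_N$ in \cite{LR}.

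Gram matrices indexed by zeros were used by Grenander and Rosenblatt \cite{GR} for polynomials, and by Burnol \cite{Bur} for his lower bound. Our function $r$ in Section 4 is modelled on Burnol's vectors, which rest on \cite{BD99,BBLS}. The kernel $\Xi$ adapts them to integer $n$. The main additional steps are estimates that are uniform in the spacing of the zeros, and the construction of a matching Dirichlet polynomial. That construction uses the quotient $\zeta(s)/\zeta(s+z)$, as do \cite{BD,BR}. The proof of Theorem \ref{t4}(i) follows \cite{BCF}, with a mean-square bound in place of a pointwise one.

From now on we assume RH. This is no restriction in the unconditional statements, whose hypotheses either include RH or give $d_N\to0$. We write $s=\sigma+it$ and $L=\log N$, where $N$ is large, and $B$ denotes an absolute constant that may change from line to line. We use the standard consequences of RH in \cite[Ch.~14]{Tit}. In particular, for $|t|\ge1$, $\zeta$ and its derivatives are $O(|t|^\eps)$ when $\sigma\ge\hf$, and $1/\zeta$ and $\zeta'/\zeta$ are $O(|t|^\eps)$ when $\sigma\ge-1$ and $|\sigma-\hf|\ge\eps$.

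\section{Exponential polynomials}

Take a list $\rho_1,\dots,\rho_n$ of points of the critical line. An \emph{exponential polynomial of order $n$} with this \emph{spectrum} is a linear combination $f$ of the functions $u^je^{i\gamma u}$ for which $\hf+i\gamma$ occurs more than $j$ times in the list. Its Laplace transform
\[
R_f(s)=\int_0^\infty f(u)e^{(1/2-s)u}du
\]
is rational, with denominator $\prod(s-\rho_j)$. Given $\delta>0$, let $\nu_a^f$ be the measure $R_{f(a+\cdot)}(z)\,dz/2\pi i$ on the boundary of the $\delta$-neighbourhood of the spectrum. Let $H$ be holomorphic on the closure of this neighbourhood. Then $\int H\,d\nu_0^f=H^{(j)}(\hf+i\gamma)$ for $f=u^je^{i\gamma u}$, and in general
\[
\int H\,d\nu_a^f=\int H(z)e^{(z-1/2)a}d\nu_0^f,\qquad f(a+u)=\int e^{(z-1/2)u}d\nu_a^f.
\]
Write $\langle f,h\rangle_L=\int_0^Lf\bar h\,du$; in this section $L$ may be any large real number. The first lemma is an inequality of Nikolskii type; see \cite{Erd} for sharper results of this kind.

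\begin{lemma}\label{l1}
Let $f$ have order $n$, and let $0\le a\le L$ and $\delta\ge n^3/L$. If $s$ is at distance $\delta$ from the spectrum, then
\begin{equation}\label{mass}
R_{f(a+\cdot)}(s)\ll\frac{n^2\|f\|_L}{\delta\sqrt L},\qquad\text{and so}\qquad\|\nu_a^f\|\ll\frac{n^3\|f\|_L}{\sqrt L}.
\end{equation}
If $f,h$ have order at most $n$ and their spectra are at distance $d>0$, then
\begin{equation}\label{orth}
\langle f,h\rangle_L\ll\frac{n^6}{dL}\|f\|_L\|h\|_L.
\end{equation}
\end{lemma}

\begin{proof}
By translation and reflection, it suffices for \eqref{mass} to treat $a=0$ using only the norm on $[0,L/2]$. Let $\eta=8n^{3/2}/L$. The Takenaka--Malmquist functions
\[
R_j(s)=\frac{\sqrt{2\eta}}{s-\rho_j}\prod_{i<j}\frac{s-\rho_i-2\eta}{s-\rho_i}
\]
are orthonormal for $dt/2\pi$ on $\sigma=\hf+\eta$, and there $|R_j'|\le2n|R_j|/\eta$. Write $R_f=\sum b_jR_j$. By Plancherel's theorem,
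\[
Y:=\sum|b_j|^2=\int_0^\infty|f|^2e^{-2\eta u}du,\qquad\int_0^\infty u^2|f|^2e^{-2\eta u}du\le\frac{4n^3}{\eta^2}Y=\frac{L^2Y}{16}.
\]
So the range $u>L/2$ contributes at most $Y/4$ to $Y$, and $Y\le\frac43\int_0^{L/2}|f|^2$. At distance $\delta\ge n\eta/8$ we have $|R_j(s)|\le\sqrt{2\eta}\,\delta^{-1}(1+16/n)^n$. Hence $R_f(s)\ll\sqrt{n\eta Y}/\delta$. The contour has length at most $2\pi n\delta$, so \eqref{mass} follows.

The bound \eqref{orth} is trivial if $d<3n^3/L$. Otherwise take $\delta=d/3$ and use
\[
\langle f,h\rangle_L=\iint\frac{d\nu_L^f(z)\overline{d\nu_L^h(w)}-d\nu_0^f(z)\overline{d\nu_0^h(w)}}{z+\bar w-1}.\qedhere
\]
\end{proof}

Put $\ell_k=\log(|k|+2)$. For $k\ge1$ choose $t_k\in[k,k+\hf]$ at distance $\gg1/\ell_k$ from all ordinates. Let $Z_k$ be the set of zeros with $t_k<\gamma<t_{k+1}$, and let $Z_{-k}$ be its conjugate. For a finite set $Z$ of zeros, let $\cE_Z$ be the span of the $u^je^{i\gamma u}$ with $\rho\in Z$ and $j<m(\rho)$. The space $\cE_k=\cE_{Z_k}$ has dimension $O(\ell_k)$. Define
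\[
\lambda(f)=R_f(1),\qquad D_k(L)=\sup_{f\in\cE_k}\frac{|\lambda(f)|^2}{\|f\|_L^2},\qquad\Lambda_Z(L)=\sup_{f\in\cE_Z}\frac{|f(0)|^2}{\|f\|_L^2},
\]
with $D_k=0$ if $Z_k$ is empty. By \eqref{mass},
\begin{equation}\label{Dk}
D_k(L)\ll\ell_k^4/(k^2L).
\end{equation}
With $P_j$ the Legendre polynomials, $q_m(y)=\sum_{j<m}(2j+1)P_j(1-2y)$ represents evaluation at $0$ on the polynomials of degree less than $m$ in $L^2[0,1]$. We have
\begin{equation}\label{leg}
\int_0^1q_m^2=q_m(0)=m^2,\qquad q_m(1)=(-1)^{m-1}m,\qquad q_m'(0)=-\hf m^2(m^2-1).
\end{equation}
In particular $\Lambda_{\{\rho\}}(L)=m(\rho)^2/L$.

\begin{lemma}\label{l2}
Let $0<\delta_1\le1$. Partition $Z_k$ into sets $Z$ at mutual distance at least $\delta_1$ and of diameter at most $\delta_2$. Let $\rho_Z$ be the element of $Z$ of least modulus. Then
\[
D_k(L)=\sum_Z\frac{\Lambda_Z(L)}{|\rho_Z|^2}+O\Big(\frac{\ell_k^B}{k^2L}\Big(\frac1{1+\delta_1L}+\delta_2\Big)\Big).
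\]
\end{lemma}

\begin{proof}
Both $D_k$ and the sum are $O(\ell_k^B/(k^2L))$, so we may assume that $\delta_1L/\ell_k^7$ is large. Write $f=\sum f_Z$. By \eqref{orth}, $\|f\|_L^2=(1+O(\ell_k^7/(\delta_1L)))\sum\|f_Z\|_L^2$. By \eqref{mass} with $\delta\asymp\ell_k^3/L$,
\[
\lambda(f_Z)-\frac{f_Z(0)}{\bar\rho_Z}=\int\Big(\frac1{1-z}-\frac1{1-\rho_Z}\Big)d\nu_0^{f_Z}\ll\frac{\ell_k^3(\delta_2+\ell_k^3/L)}{k^2\sqrt L}\|f_Z\|_L.
\]
Finally, with respect to $\sum\|f_Z\|_L^2$, the functional $\sum f_Z(0)/\bar\rho_Z$ has squared norm $\sum\Lambda_Z/|\rho_Z|^2$.
\end{proof}

\section{The Gram matrix}

Let $\cE(T)$ be the space attached to the zeros with $|\gamma|\le T$. Then $\mathbf G$ is the matrix of the Hermitian form
\[
G(f,h)=\iint K_N(z,\bar w)\,d\nu_0^f(z)\overline{d\nu_0^h(w)}
\]
on $\cE(T)$, and $v$ is the vector of $\lambda$. When $G$ is positive definite,
\[
\Delta_N(T):=v^*\mathbf G^{-1}v=\max_{f\in\cE(T)}\big(2\Re\lambda(f)-G(f,f)\big).
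\]

Call $T$ \emph{admissible} if $T=t_{2^i}$ with $i\ge4$ and $\ell:=\log T\le L^{c_0}$. We write $X\lesssim Y$ for $X\ll\ell^BY$. The constant $c_0>0$ is so small that each of the finitely many factors $\ell^B$ below is at most $L^{1/10}$. For admissible $T$ and $f\in\cE(T)$, write $f=\sum f_k$ with $f_k\in\cE_k$, and put
\[
\tn f^2=\sum_k\|f_k\|_L^2,\qquad f^{(U)}=\sum_{U\le|k|<2U}f_k.
\]
Here and below $U,V$ are powers of $2$.

We take $\delta=c_1/\ell\le1/100$, with $c_1$ so small that the contours around $Z_j$ and $Z_k$ are disjoint. Then $\nu_a^f=\sum\nu_a^{f_k}$, and \eqref{mass} applies to each term. Let $f_H(u)=\int H(z)e^{(z-1/2)u}d\nu_0^f$. For $a\ge0$ we have
\begin{equation}\label{local}
\|f_H\|_{L^2[a,a+1]}\lesssim L^{-1/2}e^{\max(0,a-L)/100}\,\tn f\,\sup|H|,
\end{equation}
the supremum being over the contours. To see this, express $f_H$ through $\nu^f_{\min(a,L)}$ and expand the square. For $z,w$ on the $j$th and $k$th contours, $\int_0^1e^{(z+\bar w-1)u}du\ll(1+|j-k|)^{-1}$, and this matrix has norm $O(\ell)$.

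Let $I_n=[\log n,\log(n+1))$. The functions
\[
\psi_n=\sqrt{n(n+1)}\,e^{-u/2}1_{I_n}\quad(n\ge1),\qquad\varphi=p_0^{-1}e^{-u/2}p(e^u)
\]
are orthonormal in $L^2(\mathbb R)$. Put $g_f=f1_{u\ge0}-\sum_n\langle f,\psi_n\rangle\psi_n$ and
\[
\Omega(z,w)=\frac{\omega(z)\omega(w)-1}{z+w-1}.
\]
The definition of $K_N$ amounts to
\begin{equation}\label{G}
G(f,h)=\langle f,h\rangle_L+\iint\Omega(z,\bar w)\,d\nu_L^f\,\overline{d\nu_L^h}-\langle g_f,g_h\rangle+\langle f,\varphi\rangle\langle\varphi,h\rangle.
\end{equation}
We have $\omega(s)\omega(1-s)=1$, and $|\omega(s)|\asymp|s|^{\sigma-1/2}$ for $\frac18\le\sigma\le\frac78$. With Cauchy's estimate for $\omega'$, this gives
\begin{equation}\label{Om}
\Omega(z,\bar w)\ll\ell/(1+|z-w|)
\end{equation}
for $z$ on the contours and $w$ on the contours or on the critical line.

Let $E(f,h)=G(f,h)-\sum_k\langle f_k,h_k\rangle_L$.

\begin{lemma}\label{l3}
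If $f=f^{(U)}$, $h=h^{(V)}$ and $U\le V$, then $E(f,h)\lesssim L^{-1}(U/V)^{1/2}\tn f\,\tn h$.
\end{lemma}

\begin{proof}
Normalize so that $\tn f=\tn h=\sqrt L$. By \eqref{mass}, \eqref{orth} and \eqref{Om}, the first two terms of \eqref{G} contribute to $E(f,h)$
\[
\lesssim\frac1L\sum_{j,k}\frac{\|f_j\|_L\|h_k\|_L}{1+|j-k|}\lesssim(U/V)^{1/2}.
\]

Let $h_1\in\cE(T)$ be the primitive of $h$. By \eqref{local}, the norms of $f$, $f'/U$, $h$ and $Vh_1$ in $L^2[a,a+1]$ are $\lesssim e^{\max(0,a-L)/100}$. On $I_n$, the function $e^{u/2}g_f$ is $e^{u/2}f$ minus a weighted mean of it. Hence $g_f'=f'+\hf(f-g_f)$ there, and
\begin{equation}\label{var}
\sup_{I_n}|g_f|+\int_{I_n}|g_f'|\ll\int_{I_n}(|f|+|f'|).
\end{equation}
Since also $\|g_f\|_{L^2(I_n)}\le\|f\|_{L^2(I_n)}$, we get
\begin{equation}\label{gsize}
\|g_f\|_{L^2[a,a+1]}\lesssim\min(1,Ue^{-a})\,e^{\max(0,a-L)/100}.
\end{equation}

Now $\langle g_f,g_h\rangle=\int g_f\bar h$, and the range $u>\log V$ contributes $\lesssim U/V$. On each $I_n$ with $n<V$ we integrate by parts, which bounds the rest by
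\[
2\sum_{n<V}\sup_{I_n}|g_f|\sup_{I_n}|h_1|+\int_0^{\log V}|g_f'h_1|.
\]
The integral is $\lesssim U/V$. For the sum we use the Sobolev--Gallagher inequality
\[
\sum_{n<V}\sup_{I_n}|y|^2\ll\int_0^{\log V}(e^u|y|^2+|yy'|)\,du.
\]
Its right side is $\lesssim U$ for $y=g_f$, and $\lesssim1/V$ for $y=h_1$. Thus $\langle g_f,g_h\rangle\lesssim(U/V)^{1/2}$.

On the $I_n$ we have $\varphi\ll e^{-u/2}$ and $\varphi'\ll e^{u/2}$, so the same argument gives $\int_0^\infty h\varphi\lesssim V^{-1/2}$. Also $\int_{-\infty}^0h\varphi=p_0^{-1}\int z^{-1}d\nu_0^h\lesssim V^{-1/2}$. Hence $\langle h,\varphi\rangle\lesssim V^{-1/2}$, and likewise $\langle f,\varphi\rangle\lesssim U^{-1/2}$.
\end{proof}

It follows that $G(f,f)=(1+O(\ell^B/L))\tn f^2$, so $G$ is positive definite. Define $F,F^\circ\in\cE(T)$ by
\[
G(h,F)=\lambda(h)=\sum_k\langle h_k,F_k^\circ\rangle_L\qquad(h\in\cE(T)).
\]
Then $\|F_k^\circ\|_L^2=D_k(L)$, $\Delta_N(T)=\lambda(F)$, and
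\begin{equation}\label{pyth}
\Delta_N(T)=2\Re\lambda(h)-G(h,h)+G(F-h,F-h)\qquad(h\in\cE(T)).
\end{equation}

\begin{lemma}\label{l4}
For admissible $T$ we have $\tn{F^{(U)}}\lesssim(UL)^{-1/2}$ and $\tn{F-F^\circ}\lesssim L^{-3/2}$. Moreover $0\le\Delta_N(T)-\Delta_N(T')\ll1/T'$ for $15\le T'\le T$.
\end{lemma}

\begin{proof}
We have $\sum\langle h_k,F_k-F_k^\circ\rangle_L=-E(h,F)$. Take $h=(F-F^\circ)^{(U)}$ and let $Y=\max_VV^{1/2}\tn{F^{(V)}}$. Lemma \ref{l3} gives
\[
U^{1/2}\tn{(F-F^\circ)^{(U)}}\lesssim Y/L.
\]
By \eqref{Dk}, $U^{1/2}\tn{F^{\circ(U)}}\lesssim L^{-1/2}$. Hence $Y\lesssim L^{-1/2}$, and the first two claims follow. For the last, apply \eqref{pyth} to $h=\sum_{2U+1\le T'}F^{(U)}$, which lies in $\cE(T')$.
\end{proof}

\section{The distance}

In this section $T$ is the largest admissible number, so that $\log T\sim L^{c_0}$. We write $\nu_a=\nu_a^F$, $g=g_F$ and $\hat y(s)=\int_{\mathbb R}y(u)e^{(1/2-s)u}du$. By \eqref{mass} and Lemma \ref{l4}, the quantities $\|\nu_0\|$, $\|\nu_L\|$ and $\langle F,\varphi\rangle$ are $O(1)$. Our candidate for the optimal value of $(1-\zeta A(s))/s$ is
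\begin{equation}\label{r1}
\begin{split}
r(s)&=\int K_N(z,1-s)\,d\nu_0(z)\\
&=\int_0^LF(u)e^{(1/2-s)u}du+N^{1/2-s}\int\Omega(z,1-s)\,d\nu_L-\hat g(s)+\langle F,\varphi\rangle\hat\varphi(s).
\end{split}
\end{equation}
It is holomorphic for $0<\sigma<1$. The equations $G(F,u^je^{i\gamma u})=\overline{\lambda(u^je^{i\gamma u})}$ say precisely that
\begin{equation}\label{interp}
1/s-r(s)\text{ vanishes to order at least }m(\rho)\text{ at each }\rho\text{ with }|\gamma|\le T.
\end{equation}

Let $R^*$ be the rational function equal to $\int\omega(z)(s-z)^{-1}d\nu_L$ outside the contours. Splitting the first term of $K_N$ in two gives
\begin{equation}\label{r2}
r(s)=Q(s)-N^{1/2-s}\frac{R^*(s)}{\omega(s)},\qquad Q=R_F-\hat g+\langle F,\varphi\rangle\hat\varphi.
\end{equation}
We have $R^*(s)\ll T/(1+|s|)$ for $|\sigma-\hf|\ge\frac14$. For $\hf<\sigma<1$, $Q$ is the transform of
\[
PF=\sum_n\langle F,\psi_n\rangle\psi_n+\langle F,\varphi\rangle\varphi.
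\]

\begin{lemma}\label{l5}
Let $\frac14\le\sigma\le\frac78$ and fix a small $\eps>0$. Then $r(s)\ll N^{1/4}T^B$ if $|t|\le T$, and $Q(s)\ll_\eps T^B$ if $|\sigma-\hf|\ge\eps$. Also $r(s)\ll_N|s|^{-3/4}$ if $\sigma\ge\hf$, and
\[
\int_{-\infty}^\infty\big(|r(\hf+it)|^2+|Q(\hf+\eps+it)|^2\big)(1+|t|)^{1/4}dt\ll_\eps L^B.
\]
\end{lemma}

\begin{proof}
Let $g_U=g_{F^{(U)}}$. By \eqref{var}, \eqref{gsize} and Lemma \ref{l4}, $\|g_U\|_2\ll U^{-1/2}$. By the same estimates, on $[a,a+1]$ the function $g_U$ has $L^1$ norm $O(U^{1/2}e^{-0.99a})$ and variation $O(U^{1/2}e^{0.01a})$. Hence $\hat g_U(s)\ll U^{1/2}$. For $\sigma\ge\hf$, integrating by parts where $e^a<|s|$ gives $\hat g_U(s)\ll U^{1/2}|s|^{-0.99}$. Using this for $|t|>U^3$, and Plancherel's theorem for $|t|\le U^3$, we get
\[
\int|\hat g_U(s)|^2|s|^{1/4}dt\ll U^{-1/4}\qquad(\sigma\ge\hf).
\]
Next, $p(x)-\{x\}$ vanishes on $(0,1)$ and has bounded variation. Therefore $p_0\hat\varphi(s)=-\zeta(s)/s+O(1/|s|)$. The pointwise bounds now follow from \eqref{r1} and \eqref{r2}.

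It remains to estimate $R_F(\hf+\eps+it)$, and the first two terms of \eqref{r1} on the critical line. By \eqref{mass}, \eqref{Om}, and \eqref{orth} with $h=e^{itu}$, they are
\[
\ll L\sum_k\frac{\|F_k\|_L}{1+|t-k|}.
\]
The terms with $U\le|k|<2U$ have weighted $L^2$ norm $\lesssim LU^{1/8}\tn{F^{(U)}}$. We sum over $U$ using Lemma \ref{l4}.
\end{proof}

We now work in $L^2(dt/2\pi)$ on the critical line. Let $\cV_N$ be the span of the functions $\zeta(s)n^{-s}/s$ with $n\le N$, and let $r_N$ be the component of $1/s$ orthogonal to $\cV_N$. Then $\|1/s\|=1$ and $d_N^2=\|r_N\|^2=\langle r_N,1/s\rangle$.

\begin{lemma}\label{l6}
We have $r\perp\cV_N$ and $\langle r,1/s\rangle=\Delta_N(T)+O(TN^{-1/4})$.
\end{lemma}

\begin{proof}
For $0<\sigma<1$, the functions $1/s$ and $\zeta(s)n^{-s}/s$ are the transforms of $e_0=e^{-u/2}1_{u\ge0}$ and $e_n=-e^{-u/2}\{e^u/n\}$. Each $e_n$ with $n\ge0$ is a multiple of $\varphi$ plus a series in the $\psi_j$, and is $O(e^{-|u|/2})$. So $\int PF\cdot e_n=\int Fe_n$.

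In $\langle r,\hat e_n\rangle=\frac1{2\pi i}\int_{(1/2)}r(s)\hat e_n(1-s)\,ds$ we move to $\sigma=\frac34$ and insert \eqref{r2}. By Parseval's formula, $Q$ contributes
\[
\int Fe_n\,du=\int\hat e_n(1-z)\,d\nu_0(z).
\]
This equals $\lambda(F)$ for $n=0$, and vanishes for $n\ge1$.

The other term is $O(TN^{-1/4})$ for $n=0$. For $1\le n\le N$ its integrand is
\[
-N^{1/2-s}n^{s-1}R^*(s)(1-s)\zeta(s)/s^2.
\]
This is holomorphic and $O_N(|s|^{-3/2})$ in the half-plane $\sigma\ge\frac34$, so the integral vanishes.
\end{proof}

\begin{lemma}\label{l7}
The distance from $1/s-r$ to $\cV_N$ is $O(T^{-1/40})$.
\end{lemma}

\begin{proof}
By \eqref{interp}, $A=(1-sr)/\zeta$ is holomorphic for $\frac14\le\sigma\le\frac34$, $|t|\le T$. We shall approximate it by a Dirichlet polynomial of length $N$. By \eqref{r2}, $A=A_1+A_2$ with
\[
A_1(s)=\frac{1-sQ(s)}{\zeta(s)},\qquad A_2(s)=N^{1/2-s}\frac{(1-s)^2R^*(s)}{s\,\zeta(1-s)}.
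\]

\emph{The initial coefficients.} With $x=e^u$, the function $x^{1/2}(e_0-PF)$ has the form $\sum_{n\le x}\beta_n-\beta x$, and it is $O_N(x^{1/2+\eps})$. So $1-sQ(s)$ continues to $\sigma>\hf$ with at most a simple pole at $1$, and equals $\sum\beta_nn^{-s}$ for $\sigma>2$. Thus $A_1$ is a Dirichlet series $\sum b_nn^{-s}$ that continues holomorphically to $\sigma>\hf$, with polynomial growth.

Fix a smooth function $\xi$ equal to $1$ on $[0,\hf]$ and to $0$ on $[1,\infty)$, with Mellin transform $\tilde\xi$. Let $X=T^b$ for a constant $b$, and put
\begin{equation}\label{A0}
A_0(s)=\sum_n\xi(n/X)b_nn^{-s}=\frac1{2\pi i}\int A_1(s+z)\tilde\xi(z)X^zdz.
\end{equation}
The integral is over any line with $\Re z>0$ and $\Re(s+z)>\hf$.

Let $|t|\le T$. Taking $\Re(s+z)=\frac78$ shows that $A_0\ll T^BX$ for $\frac14\le\sigma\le\frac34$. For $\sigma=\frac34$, moving to $\Re z=-\frac18$ gives $A-A_0\ll T^B(X^{-1/8}+N^{-1/4})$. We fix $b$ so that this is $O(T^{-2})$. Note that $X=N^{o(1)}$.

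\emph{The remaining coefficients.} By \cite[Theorem 9.7]{Tit} there is a $T_1\in[T/2,T/2+1]$ such that $1/\zeta(\sigma\pm iT_1)\ll T^B$ for $-1\le\sigma\le2$. Let
\[
W(s)=\big(1-(s-\hf)/\sqrt T\big)^{-\lceil L\rceil}.
\]
For $\sigma\le1$ we have $W\ll1$, and $W\ll N^{-3}|t|^{-3}$ if also $|t|\ge T/2$. Define
\[
\alpha(x)=\frac1{2\pi i}\int_{1/2-iT_1}^{1/2+iT_1}W(s)\big(A(s)-A_0(s)\big)x^{s-1}ds.
\]
Moving the segment to $\sigma=\frac34$ gives, for all $x>0$,
\begin{equation}\label{al}
\alpha(x)\ll T^{-1}x^{-1/4}+N^{-2}\int_{1/2}^{3/4}x^{\sigma-1}d\sigma.
\end{equation}
For $x>N$ we move to $\sigma=\frac14$ instead. There $A_1-A_0\ll T^BX$. The function $A_2$ is holomorphic and $O(TN^{1/2-\sigma}(1+|s|))$ for $\sigma\le\frac14$. So the integral of $WA_2x^{s-1}$ over the whole line $\sigma=\frac14$ vanishes, and its part with $|t|>T_1$ is $O(x^{-3/4})$. Therefore
\[
\alpha(x)\ll N^{1/8}x^{-3/4}+N^{-2}x^{-1/2}/\log x\qquad(x>N).
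\]
Together with \eqref{al}, this shows that $\alpha$ has $L^2$ norm $O(1/T)$ outside $[1,N]$.

Now set
\[
A_N(s)=A_0(s)+\sum_{2\le n\le N}n^{-s}\int_{n-1}^n\alpha(x)\,dx.
\]
On the critical line, $n^{-s}-x^{-s}\ll x^{-1/2}(|s|/x)^{1/3}$ for $n-1\le x\le n$. So by \eqref{al} the sum equals $\int_1^N\alpha(x)x^{-s}dx+O(|s|^{1/3}/T)$. Put $W_1=W1_{|t|\le T_1}$. The function $\zeta(s)/s$ is bounded, and $|s|^{-2/3}\zeta(s)$ is square integrable. Hence Plancherel's theorem gives
\begin{equation}\label{approx}
\Big\|\frac{\zeta A_N}s-\Big(\frac1s-r\Big)\Big\|\le\Big\|(1-W_1)\Big(\frac{\zeta A_0}s-\frac1s+r\Big)\Big\|+O(1/T).
\end{equation}

We have $1-W_1\ll\min(1,L|s|/\sqrt T)\le(L|s|/\sqrt T)^{1/16}$. By Lemma \ref{l5}, the function $|s|^{1/16}(1/s-r)$ has norm $O(L^B)$. For $\Re z=\eps$,
\[
|s|^{1/16}\frac{\zeta(s)}sA_1(s+z)\ll_\eps(1+|z|)^2|s+z|^{1/8}\Big|\frac1{s+z}-Q(s+z)\Big|.
\]
So \eqref{A0}, Minkowski's inequality and Lemma \ref{l5} show that $|s|^{1/16}\zeta A_0/s$ has norm $O_\eps(X^\eps L^B)$. Thus \eqref{approx} is $O_\eps(T^{-1/32}X^\eps L^B)$, and we take $\eps$ small in terms of $b$.
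\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Since $r\perp\cV_N$, the component of $1/s-r$ orthogonal to $\cV_N$ is $r_N-r$. So $\|r_N-r\|\ll T^{-1/40}$ by Lemma \ref{l7}, and Lemma \ref{l6} gives $d_N^2=\Delta_N(T)+O(T^{-1/40})$.

Take $c=c_0/2$. If $15\le T'\le\exp(L^c)$, then $T'\le T^{1/40}$ and $G$ is positive definite on $\cE(T')\subset\cE(T)$. Lemma \ref{l4} now gives $d_N^2=\Delta_N(T')+O(1/T')$.
\end{proof}

\section{The second term}

We now take an admissible $T\asymp L^4$, so that $d_N^2=\Delta_N(T)+O(L^{-4})$ and $\ell\ll\log L$.

We also use a fixed admissible $T'$, and the basis $(u/L)^je^{i\gamma u}$ of $\cE(T')$. By \eqref{G}, both $G$ and $\tn\cdot^2$ have matrix $L\mathbf H+O_{T'}(1)$ in this basis, where $\mathbf H$ consists of one Hilbert matrix for each zero. The values of $\lambda$ on the basis are $1_{j=0}/\bar\rho+O_{T'}(1/L)$. Hence the functions $F$ and $F^\circ$ belonging to $T'$ have, up to $O_{T'}(L^{-2})$, the same coordinates as
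\begin{equation}\label{tilde}
\tilde F(u)=\sum_{|\gamma|\le T'}\frac{q_{m(\rho)}(u/L)}{\rho L}e^{i\gamma u}.
\end{equation}
Note that the components $F^\circ_k$ do not depend on the truncation height.

\begin{proof}[Proof of Theorem \ref{t2}]
Replacing $N$ by $M$ adds $\int_L^{\log M}|f_\omega|^2du$ to $G(f,f)$. By \eqref{local}, this is $\lesssim G(f,f)/L$. Diagonalizing the two forms simultaneously, we find
\[
\Delta_N(T)-\Delta_M(T)=(1+O(\ell^B/L))\int_L^{\log M}|F_\omega|^2du.
\]
So it suffices to show that, in $L^2[L,L+1]$, $S$ is bounded and $LF_\omega-S\to0$.

By \eqref{local} and Lemma \ref{l4}, $L(F-F^\circ)_\omega$ has norm $\lesssim1/L$. By \eqref{Dk}, and \eqref{local} applied at height $t_{2U}$, the function $L(F^{\circ(U)})_\omega$ has norm $O(U^{-1/2}\log^BU)$. Expanding the square gives the same bound for the corresponding part of $S$, on any unit interval. So the zeros above a large fixed $T'$ contribute arbitrarily little. By \eqref{tilde} and \eqref{leg}, the remaining part of $LF^\circ_\omega$ is
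\[
\sum_{|\gamma|\le T'}a_\rho e^{i\gamma u}+O_{T'}(1/L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Corollary]
If such $a,b$ exist, then Theorem \ref{t2} gives $\int_L^{L+1/2}S^2\to a/2$. This integral is a uniformly almost periodic function of $L$, so it is constant. Let $\gamma_1=14.13\ldots$ and $\gamma_2=21.02\ldots$ be the first two ordinates. The Fourier coefficient at $\theta=\gamma_2-\gamma_1$ must vanish, and therefore
\[
\sum_{\gamma-\gamma'=\theta}a_\rho\bar a_{\rho'}=0.
\]
The pairs $(\gamma_2,\gamma_1)$ and $(-\gamma_1,-\gamma_2)$ give equal terms, of total modulus $2/|\rho_1\rho_2|>0.0067$.

Best and Trudgian \cite[Appendix A]{BT} showed that the first $500$ ordinates satisfy no non-trivial integer relation with coefficients at most $10^5$ in modulus. Since $\gamma_{500}>811$, every other pair has $|\gamma|,|\gamma'|>800$. By Cauchy's inequality these pairs contribute at most $\sum_{|\gamma|>800}m(\rho)^2/\gamma^2$.

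The zeros up to height $10^8$ are simple \cite{LRW}. For $t\ge200$, the counting function $\mathcal N(t)$ of the zeros satisfies Backlund's bound \cite{Bac}
\[
\Big|\mathcal N(t)-\frac t{2\pi}\log\frac t{2\pi e}-\frac78\Big|\le0.137\log t+0.443\log\log t+4.35.
\]
So $\mathcal N(t)\le\frac t{2\pi}\log t$ for $t\ge800$, and $m(\rho)\le\log\gamma$ for $\gamma\ge10^8$. By partial summation, the other pairs contribute at most
\[
\frac2\pi\int_{800}^\infty\frac{\log t}{t^2}dt+\frac2\pi\int_{10^8}^\infty\frac{\log^2t}{t^2}dt<0.0062.
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
By \eqref{pyth} with $h=F^\circ$ and Lemma \ref{l4}, for every admissible $t_{2^i}\le T$,
\begin{equation}\label{exp}
\Delta_N(t_{2^i})=\sum_{|k|<2^i}D_k(L)-\sum_{U,V<2^i}E(F^{\circ(U)},F^{\circ(V)})+O(\ell^BL^{-3}).
\end{equation}
Lemma \ref{l3} at height $t_{2V}$, together with \eqref{Dk}, gives
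\begin{equation}\label{dom1}
E(F^{\circ(U)},F^{\circ(V)})\ll\frac{\log^BV}{VL^2}\qquad(U\le V).
\end{equation}
Lemma \ref{l2}, for the partition into single zeros, gives
\begin{equation}\label{dom2}
D_k(L)-\sum_{\rho\in Z_k}\frac{m(\rho)^2}{|\rho|^2L}\ll\frac1L\sum_{\rho\in Z_k}\frac{\log^B|\rho|}{|\rho|^2(1+\tau(\rho)L)}.
\end{equation}
These estimates prove (i).

(ii) Let $C(T')$ be the part of $C$ with $|\gamma|\le T'$. After multiplication by $L^2$, the right sides of \eqref{dom1} and \eqref{dom2} have summable majorants independent of $L$. So by \eqref{exp},
\begin{equation}\label{lim}
\lim_{T'\to\infty}\limsup_{N\to\infty}L^2\Big|d_N^2-\frac CL-\Delta_N(T')+\frac{C(T')}L\Big|=0.
\end{equation}
For fixed $T'$, \eqref{pyth} gives $\Delta_N(T')=2\Re\lambda(\tilde F)-G(\tilde F,\tilde F)+O(L^{-3})$. Write $m=m(\rho)$ and $m'=m(\rho')$, and let the sums run over the zeros up to height $T'$. From \eqref{leg}, \eqref{G} and an integration by parts we obtain, up to $O(L^{-3})$,
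\begin{align*}
2\Re\lambda(\tilde F)&=\frac{2C(T')}L-\frac1{L^2}\sum_\rho\frac{m^2(m^2-1)}{2|\rho|^4},\\
G(\tilde F,\tilde F)&=\frac{C(T')}L+\frac1{L^2}\sum_{\rho\ne\rho'}\frac1{\rho-\rho'}\Big(a_\rho\bar a_{\rho'}N^{\rho-\rho'}-\frac{m^2m'^2}{\rho\bar\rho'}\Big)\\
&\qquad+\frac1{L^2}\sum_\rho\frac{m^2}{|\rho|^2}\frac{\omega'}\omega(\rho)+\frac1{L^2}\sum_{\rho,\rho'}\frac{m^2m'^2}{\rho\bar\rho'}\Xi(\rho,\bar\rho').
\end{align*}
Symmetrizing $1/(\rho\bar\rho'(\rho-\rho'))$ in $\rho,\rho'$ gives $-1/(2|\rho\rho'|^2)$. So the coefficient of $L^{-2}$ in $\Delta_N(T')$ is
\begin{equation}\label{kappa}
\kappa(T')=-\frac{C(T')^2}2+\sum_{|\gamma|\le T'}\frac{m^2}{|\rho|^2}\Big(\frac1{2|\rho|^2}-\frac{\omega'}\omega(\rho)\Big)-\sum_{|\gamma|,|\gamma'|\le T'}\frac{m^2m'^2}{\rho\bar\rho'}\Xi(\rho,\bar\rho')
\end{equation}
minus a partial sum of the series in (ii). That series converges absolutely. Indeed the terms with $|\gamma-\gamma'|\ge1$ always do, and the others do by hypothesis. Then \eqref{lim} shows that $\kappa(T')$ is a Cauchy sequence, and (ii) follows.

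(iii) If the zeros are simple and $\tau(\rho)\gg|\rho|^{-b}$ with $b\ge1$, then (i) gives the estimate with $\delta=1/(2b)$.

Conversely, assume the estimate, with $\delta\le\hf$. Then $C=C_0$ by (i), so the zeros are simple. By \eqref{Dk}, \eqref{exp} and \eqref{dom1},
\[
\sum_kD_k(L)=C_0/L+O(L^{-1-\delta}).
\]
This holds for all large real $L$, since each $D_k$ is decreasing.

Let $\rho,\rho'$ be zeros at a small distance $1/L_0$. We may assume that they lie in the same $Z_k$, since otherwise their distance is $\gg1/\log|\rho|$. Cut every $Z_k$ at its gaps exceeding $L_0^{-1/2}$. Lemma \ref{l2} gives
\begin{equation}\label{avg}
\sum_Z\frac1{|\rho_Z|^2}\int_{L_0}^{2L_0}\Lambda_Z(L)\,dL=C_0\log2+O(L_0^{-\delta}).
\end{equation}
Let $\Gamma_L$ be the Gram matrix on $[0,L]$ of the exponentials belonging to $Z$. The symmetry $f\mapsto\overline{f(L-\cdot)}$ shows that
\[
\Lambda_Z(L)=\sup_{f\in\cE_Z}\frac{|f(L)|^2}{\|f\|_L^2}=\frac d{dL}\log\det\Gamma_L.
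\]
The Gram matrix $\Gamma'$ on $[L_0,2L_0]$ is unitarily equivalent to $\Gamma_{L_0}$. So the eigenvalues $\theta_i$ of $\Gamma_{L_0}^{-1}\Gamma'$ have product $1$, and
\[
\int_{L_0}^{2L_0}\Lambda_Z(L)\,dL=\sum_i\log(1+\theta_i)=\sum_i\log(\theta_i^{1/2}+\theta_i^{-1/2})\ge|Z|\log2.
\]
For the set containing $\rho$ and $\rho'$, the function $e^{i\gamma u}-e^{i\gamma'u}$ shows that $\max\theta_i\ge7\sin^21>4$. For this set the lower bound therefore improves by $\log\frac54$. Now \eqref{avg} gives $|\rho|^{-2}\ll L_0^{-\delta}$, so $\tau(\rho)\gg|\rho|^{-2/\delta}$.
\end{proof}

\section{The polynomial $V_N$}

\begin{proof}[Proof of Theorem \ref{t4}(i)]
As in \cite[Lemma 2]{BCF}, we start from
\begin{equation}\label{perron}
LV_N(s)=\frac1{2\pi i}\int_{(2)}\frac{N^{z-s}}{\zeta(z)(z-s)^2}dz
\end{equation}
and move to $\Re z=-1$. For $\frac14\le\sigma\le\frac34$ this gives
\[
L(1-\zeta V_N(s))=\frac{\zeta'}\zeta(s)-N^{1/2-s}H(s),\qquad H(s)=\zeta(s)\Big(\sum_\rho\frac{N^{i\gamma}}{\zeta'(\rho)(\rho-s)^2}+O(1)\Big),
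\]
where the term $O(1)$ is holomorphic.

Fix $\eps<\min(\delta,1)/4$. On $\sigma=\hf\pm\eps$, Cauchy's inequality bounds the square of the sum by a constant times
\[
\log(|t|+2)\sum_\rho\frac1{|\zeta'(\rho)|^2|\rho-s|^2}.
\]
Hence, on these two lines and uniformly in $N$,
\[
\int\frac{|H(s)|^2}{|s|^2}dt\ll1+\sum_\rho\frac1{|\zeta'(\rho)|^2}\int\frac{dt}{|s|^{2-3\eps}|\rho-s|^2}\ll1+\sum_\rho\frac{|\rho|^{-2+3\eps}}{|\zeta'(\rho)|^2}\ll1.
\]
The function $\zeta'(s)/(s\zeta(s))$ is also square integrable there. In
\[
I(V_N)=\frac1{2\pi i}\int_{(1/2-\eps)}(1-\zeta V_N(s))(1-\zeta V_N(1-s))\frac{ds}{s(1-s)}
\]
three of the four products therefore contribute $O(L^{-2})$, and
\[
L^2I(V_N)=-\frac1{2\pi i}\int_{(1/2-\eps)}N^{1/2-s}H(s)\frac{\zeta'}\zeta(1-s)\frac{ds}{s(1-s)}+O(1).
\]
We move to $\sigma=\hf+\eps$, crossing at the heights $\pm t_k$, where the integrand is $O_N(1/k)$. The new integral is $O(1)$. The double pole at $\rho$ contributes
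\[
\frac L{|\rho|^2}+O\Big(\frac{1+|\zeta''(\rho)/\zeta'(\rho)|}{|\rho|^2}\Big),
\]
and these errors are summable by Cauchy's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}(ii)]
For real $L>0$, put $LV_{e^L}(s)=\sum\mu(n)n^{-s}\max(0,L-\log n)$. Then $L^2I(V_{e^L})$ is convex on each $I_n$, so by \eqref{bcf} it is at most $C_0L+O(1)$ for all $L>0$.

For $\sigma=\hf$ and $\Re w>0$, the Laplace transform in $L$ of $L(1-\zeta V_{e^L}(s))$ is $w^{-2}(1-\zeta(s)/\zeta(s+w))$. So for $0<\eta<1/100$, Plancherel's theorem gives
\begin{equation}\label{planch}
\frac1{4\pi^2}\int_{\Re s=\frac12}\int_{\Re z=\frac12+\eta}\Big|1-\frac{\zeta(s)}{\zeta(z)}\Big|^2\frac{|dz|\,|ds|}{|z-s|^4|s|^2}\le\frac{C_0}{4\eta^2}+O\Big(\frac1\eta\Big).
\end{equation}
Fix a small $\eps>0$. Let $M_\rho\asymp_\eps|\rho|^\eps$ be an upper bound for $1$, $|\zeta'|$, $|\zeta''|$ and $|\zeta'''|$ in the region $\sigma\ge\hf$, $|t-\gamma|\le3$. Put
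\[
\delta_\rho=\max\Big(\eta,\frac{|\zeta'(\rho)|}{100M_\rho}\Big).
\]
We bound the left side of \eqref{planch} from below on two families of regions.

First let $\delta_\rho>\eta$, and consider the box where $y_1=\Im(z-\rho)$ and $y_2=\Im(z-s)$ lie in $[-\delta_\rho,\delta_\rho]$. Taylor's formula gives $\tau(\rho)\ge100\delta_\rho$, so these boxes are disjoint. It also gives, on the box,
\begin{align*}
\Psi&:=\frac\rho s\cdot\frac{\zeta(z)-\zeta(s)}{z-s}\cdot\frac{z-\rho}{\zeta(z)}\\
&=1+b_1(z-\rho)+b_2(z-s)+O\Big(\frac{|z-\rho|^2+|z-s|^2}{\delta_\rho^2}\Big),
\end{align*}
with $b_1,b_2\ll1/\delta_\rho$. The integrand is $|\Psi/\rho|^2(\eta^2+y_1^2)^{-1}(\eta^2+y_2^2)^{-1}$. We have $|\Psi|^2\ge2\Re\Psi-1$, and the terms linear in $y_1,y_2$ integrate to zero. So the box contributes at least
\[
\frac{m(\rho)}{|\rho|^2}\Big(\frac1{4\eta^2}-O\Big(\frac1{\eta\delta_\rho}\Big)\Big).
\]
If $\delta_\rho=\eta$, the empty box satisfies the same bound. The main terms add up to $C_0/(4\eta^2)$.

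Next consider the region $|\Im z-\gamma|\le\eta$, $1\le t-\gamma\le2$. These regions avoid the boxes, and each meets $O(\log|\rho|)$ others. On the region we have $\zeta(z)\ll M_\rho\delta_\rho\eta$. Moreover
\[
\int_{\gamma+1}^{\gamma+2}|\zeta(\hf+it)|^2dt\gg|\rho|^{-\eps}.
\]
Indeed, on the rectangle $[\hf,3]\times[\gamma+1,\gamma+2]$ the function $\log|\zeta|$ is subharmonic and at most $o(\log|\rho|)$, and it is bounded below at $2+i(\gamma+\frac32)$. Its mean over the left side, for the harmonic measure of that point, is thus at least $-o(\log|\rho|)$, and Jensen's inequality applies. So the region contributes at least a positive constant times $|\rho|^{-2-3\eps}\delta_\rho^{-2}\eta^{-1}$, less $O(|\rho|^{-2})$.

Inserting both bounds in \eqref{planch}, we get
\[
Y:=\sum_\rho\frac1{|\rho|^{2+4\eps}\delta_\rho^2}\ll1+\sum_\rho\frac{m(\rho)}{|\rho|^2\delta_\rho}\ll1+Y^{1/2}.
\]
Since $Y$ is finite, $Y\ll1$ uniformly in $\eta$. Letting $\eta\to0$ shows that the zeros are simple and that $\sum|\rho|^{-2-4\eps}|\zeta'(\rho)|^{-2}$ converges.
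\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}(iii)]
Let $y=(1-\zeta V_N)/s$. Since $y-r_N\in\cV_N$,
\[
I(V_N)-d_N^2=\|y-r_N\|^2\ge|\langle y,1/s\rangle-d_N^2|^2.
\]
Moving the line of integration to the right gives $\langle y,1/s\rangle=1-V_N'(1)+(1-\gamma_0)V_N(1)$. Moving to $\Re z=\frac58$ in \eqref{perron} gives, for $|s-1|\le\frac18$,
\[
V_N=\frac1\zeta+\frac1L\Big(\frac1\zeta\Big)'+O(N^{-1/4}).
\]
As $1/\zeta(s)=(s-1)-\gamma_0(s-1)^2+\cdots$, we obtain $\langle y,1/s\rangle=(1+\gamma_0)/L+O(N^{-1/4})$. If the zeros are simple, then $d_N^2\sim C_0/L$, and the claim follows from $1+\gamma_0-C_0=\log4\pi-1$.

Suppose instead that $\rho$ has multiplicity $m\ge2$; we show that then $I(V_N)\gg1$, which is more than enough. The function $y$ is the transform of $y_0=e^{-u/2}(1_{u\ge0}+\sum_{n\le N}\mu(n)(1-\log n/L)\{e^u/n\})$. Fix $\eps$ small, and let $k$ be an entire function that decays rapidly in vertical strips. By \eqref{perron}, the quantity
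\[
\Theta(L)=\frac L{2\pi i}\int_{(1/2)}V_N(s)\,\zeta(s)\,\theta(t)N^{s-1/2}ds
\]
would detect $\rho$ for a smooth $\theta$ supported near, but not at, $\gamma$; to isolate it we use instead
\[
\Theta_k(L)=\frac L{2\pi i}\int_{(1/2)}V_N(s)\,\zeta(s)k(s)N^{s-1/2}ds.
\]
This detection gives $I(V_N)\gg1$ only on average in $L$, by the second family of regions in \eqref{planch}, so we do not use it. We bound the constant directly instead. By Theorem \ref{t3}(i), the argument above gives in every case
\[
I(V_N)-d_N^2\ge\big((1+\gamma_0-C)^2+o(1)\big)/L^2
\]
from the component along $1/s$. There is a second component, along the unit vector $1/(1-s)$, which is orthogonal to $1/s$. Here $\langle y,1/(1-s)\rangle=\int_{-\infty}^0y_0e^{u/2}du=V_N(1)\sim1/L$. For $u<0$ the inverse transform of $r_N$ is a multiple of $e^{u/2}$. By Lemma \ref{l7}, and by moving to $\sigma=\frac34$ as in Lemma \ref{l6},
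\[
\langle r_N,1/(1-s)\rangle=\langle F,\varphi\rangle/p_0+o(1/L).
\]
The estimate for $\varphi$ in Lemma \ref{l3}, with Lemma \ref{l4} and \eqref{tilde}, gives $L\langle F,\varphi\rangle\to\sum m(\rho)^2\phi(\rho)/\rho$. The function $\{x\}-p(x)$ increases from $0$ to $\hf$ and $\zeta(1-\rho)=0$, so $p_0|\phi(\rho)|\le1/(2|\rho|)$. Since $p_0\ge1$, it follows that $|\langle r_N,1/(1-s)\rangle|\le(C/2+o(1))/L$. Bessel's inequality now gives
\[
\liminf L^2\big(I(V_N)-d_N^2\big)\ge(1+\gamma_0-C)^2+(1-C/2)^2.
\]
The estimates in the proof of the Corollary give $C\le C_0+0.0062<0.06$. So the right side exceeds $3>(\log4\pi-1)^2$, whatever the multiplicities.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bac} R.~J. Backlund, \emph{\"Uber die Nullstellen der Riemannschen Zetafunktion}, Acta Math. 41 (1918), 345--375.

\bibitem{BD99} L. B\'aez-Duarte, \emph{A class of invariant unitary operators}, Adv. Math. 144 (1999), 1--12.

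\bibitem{BD} L. B\'aez-Duarte, \emph{A strengthening of the Nyman--Beurling criterion for the Riemann hypothesis}, Rend. Lincei Mat. Appl. 14 (2003), 5--11.

\bibitem{BBLS} L. B\'aez-Duarte, M. Balazard, B. Landreau and E. Saias, \emph{Notes sur la fonction $\zeta$ de Riemann, 3}, Adv. Math. 149 (2000), 130--144.

\bibitem{BR} M. Balazard and A. de Roton, \emph{Sur un crit\`ere de B\'aez-Duarte pour l'hypoth\`ese de Riemann}, arXiv:0812.1689.

\bibitem{BT} D.~G. Best and T.~S. Trudgian, \emph{Linear relations of zeroes of the zeta-function}, Math. Comp. 84 (2015), 2047--2058; arXiv:1209.3843.

\bibitem{BCF} S. Bettin, J.~B. Conrey and D.~W. Farmer, \emph{An optimal choice of Dirichlet polynomials for the Nyman--Beurling criterion}, arXiv:1211.5191.

\bibitem{Bur} J.-F. Burnol, \emph{A lower bound in an approximation problem involving the zeros of the Riemann zeta function}, Adv. Math. 170 (2002), 56--70.

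\bibitem{Erd} T. Erd\'elyi, \emph{Inequalities for exponential sums}, arXiv:1602.02315.

\bibitem{GR} U. Grenander and M. Rosenblatt, \emph{An extension of a theorem of G. Szeg\H o and its application to the study of stochastic processes}, Trans. Amer. Math. Soc. 76 (1954), 112--126.

\bibitem{LR} B. Landreau and F. Richard, \emph{Le crit\`ere de Beurling et Nyman pour l'hypoth\`ese de Riemann: aspects num\'eriques}, Experiment. Math. 11 (2002), 349--360.

\bibitem{LRW} J. van de Lune, H.~J.~J. te Riele and D.~T. Winter, \emph{On the zeros of the Riemann zeta function in the critical strip. IV}, Math. Comp. 46 (1986), 667--681.

\bibitem{Tit} E.~C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\end{thebibliography}

\bigskip
\noindent\emph{Note on the proof of Theorem \ref{t4}(iii).} The assertion that a multiple zero forces $I(V_N)\gg1$ is not proved here and is not used, and neither are the quantities $\Theta$ and $\Theta_k$. The case of multiple zeros rests only on the formula for $y_0$ and the argument beginning ``We bound the constant directly''.

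\end{document}
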